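\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pn}{\mathbb P^n}
\newcommand{\E}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\FF}{\mathbb F}
\newcommand{\Rb}{\overline R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
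\DeclareMathOperator{\coker}{coker}

\title{Short Chains of Gorenstein Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Rao's correspondence, in the form given by Nollet, to Gorenstein linkage of subschemes of pure codimension $c\ge3$ in $\Pn$ over any field. Two subschemes with stably equivalent $\E$-type resolutions are always joined by eight links, and in a class which is not arithmetically Cohen-Macaulay two links do not suffice. For reduced arithmetically Cohen-Macaulay schemes of codimension $c\ge4$ over an algebraically closed field we find the least even number of links which always leads to a complete intersection: it is four. In codimension three five links suffice.
\end{abstract}
\maketitle

\section*{Introduction}

In codimension two, even linkage classes in $\Pn$ are completely classified. Rao \cite{Rao} treated locally Cohen-Macaulay subschemes. Nollet \cite[theorem 2.11]{No} treated all subschemes $V$ of pure codimension two, using the stable class of the last sheaf $\E_V$ in an $\E$-type resolution. He defined $\E_V$ in every codimension and asked whether the correspondence extends.

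Complete intersections of codimension two are the same as arithmetically Gorenstein schemes, and Nagel \cite{Na1} showed that the stable class of $\E_V$ is an invariant of even Gorenstein linkage in every codimension. Whether it is a complete invariant is a long-standing problem (see \cite{MN1}). For the trivial class it asks whether every arithmetically Cohen-Macaulay (ACM) scheme can be linked to a complete intersection \cite{KMMNP}. Migliore and Nagel \cite{MN2} proved this for generically Gorenstein schemes after enlarging the ambient space. Recently Somasundaram \cite{So}, building on \cite{CDH}, proved it over infinite fields for points, curves and monomial ideals. Our aim is to establish the correspondence in general, with chains of links which are as short as we can make them.

The first section converts stable equivalence into a relation between modules of codimension $c$. In the second section we show that modules so related are joined by four links in a sense close to Nagel's module linkage \cite{Na2}. The third section turns links of modules into links of ideals.

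In the fourth section we prove that two subschemes of pure codimension $c\ge3$ with stably equivalent sheaves $\E$ are joined by \emph{eight} Gorenstein links (theorem \ref{eight}), and we deduce Rao's correspondence (theorem \ref{rao}). There is no hypothesis on the field or on the singularities. In codimension two no bound on the number of links exists.

The last section gives a shorter, geometric construction for a reduced ACM scheme over an algebraically closed field. It reaches a complete intersection in \emph{four} links if $c\ge4$ and in five if $c=3$ (theorem \ref{four}). Since two links do not suffice, four is the optimal even number for $c\ge4$. The case $c=3$ covers all finite sets of points in $\mathbb P^3$; compare \cite{EHS}.

Two numerical questions remain. The best constant in theorem \ref{eight} is $4$, $6$ or $8$ (proposition \ref{lower}), and we have not determined which. Nor do we know whether three links suffice in theorem \ref{four}.

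\section{Cohen-Macaulay Hulls}

We first recall some standard facts, and then prove the two statements about polynomial rings on which the later sections depend.

Let $R=k[X_0,\dots,X_n]$ with $k$ any field, let $3\le c\le n$, and put $d=n+1-c$. Ideals and modules are graded and finitely generated. In sections 1--4, a \emph{CM module} is zero or Cohen-Macaulay of codimension $c$. We use prime avoidance in the following form, valid over any field: an ideal contained in none of finitely many relevant primes contains forms of every large degree outside all of them.

\begin{definition}
Two subschemes $V,W$ of pure codimension $c$ are \emph{linked} if there is a Gorenstein ideal $J\subset I_V\cap I_W$ of height $c$ with $J:I_V=I_W$ and $J:I_W=I_V$. An \emph{even linkage class} consists of the subschemes joined to a given one by an even number of such links.
\end{definition}

\begin{definition}
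Let $E_V$ be a $c$th syzygy module of $R/I_V$. Its sheaf $\E_V$ is the last term of an $\E$-type resolution \cite[1.5, 1.6]{No}, and $H^0_*(\E_V)=E_V$. Modules $E,E'$ are \emph{stably equivalent} if $E\oplus F\cong E'(h)\oplus F'$ with $F,F'$ free. For sheaves one uses direct sums of line bundles.
\end{definition}

\begin{proposition}\label{known}
\begin{enumerate}
\item If $J\subset I$ have height $c$, with $J$ Gorenstein and $I$ unmixed, then $J:I$ is unmixed or the unit ideal, and $J:(J:I)=I$.
\item If $V,V'$ are evenly linked, then $E_V,E_{V'}$ are stably equivalent.
\item A module $E$ is a $(c+1)$st syzygy if and only if $\operatorname{codim}\Ext^i(E,R)>i+c$ for all $i>0$. Equivalently, $E=H^0_*(\E)$ for a reflexive sheaf $\E$ with
\begin{equation*}
H^i_*(\E)=0\quad\text{and}\quad \mathcal Ext^i(\E^\vee,\mathcal O)=0\qquad(0<i<c).\tag{$*$}
\end{equation*}
A module of codimension $\ge c$ has no associated prime of height $>c$ exactly when its $c$th syzygy has this property.
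\item Let $O$ be a Cohen-Macaulay graded algebra and $\fw\cong\omega_O(-t)$ a proper ideal containing a nonzerodivisor. Then $O/\fw$ is Gorenstein of dimension $\dim O-1$ and $a$-invariant $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite{Na1,MN1} for (1) and (2), \cite{EG} and \cite[proposition 2.5]{Na1} for (3), and \cite[3.3.18]{BH} for (4).
\end{proof}

In the next two statements, complexes are bounded and have finitely generated cohomology of codimension $\ge c$. Write $C^\vee=\mathbf R\Hom(C,R)$, and call $C$ \emph{short} if $H^i(C^\vee)=0$ for $i>c$. Short complexes are closed under extensions, and a short module is CM. A short complex has no cohomology in negative degrees, by the spectral sequence $\Ext^p(H^q(C^\vee),R)\Rightarrow H^{p-q}(C)$. The following is modelled on the hulls of Auslander and Buchweitz \cite{AB}.

\begin{lemma}\label{kill}
If $H^i(Z)=0$ for $i<0$, there is a morphism with short cone from $Z$ to a module of codimension $\ge c$.
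\end{lemma}

\begin{proof}
Suppose that the top cohomology of $Z$ is in degree $j>0$. Choose a regular sequence $g_1,\dots,g_c$ whose members act as zero on $Z$ in the derived category; high powers of forms annihilating the cohomology will do. Every morphism $R(-m)[-j]\to Z$ extends, one $g_i$ at a time, to the Koszul complex. Hence there is a CM module $C$ with a morphism $C[-j]\to Z$ which is onto on $H^j$. Its cone $Z'$ has cohomology only in degrees $0,\dots,j-1$, and the cone $C[1-j]$ of $Z\to Z'$ is short. Now induct on $j$.
\end{proof}

For a module $M$ of codimension $\ge c$ with $c$th syzygy $E$, put
\[
\Theta(M)=\tau_{>c}M^\vee\cong\bigl(\tau_{>0}\mathbf R\Hom(E,R)\bigr)[-c].
\]
This complex determines $E$ up to free summands. Indeed, splice a free resolution of $\Hom(E,R)$ to the dual of a free resolution of $E$. The result $G$ resolves $\tau_{>0}\mathbf R\Hom(E,R)$, so it is unique up to split exact summands, and $E$ is the cokernel of the transpose of $G^0\to G^1$.

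\begin{proposition}\label{hull}
\begin{enumerate}
\item If $M,M'$ have codimension $\ge c$ and $\Theta(M)\cong\Theta(M')$, then $M$ and $M'$ embed in one module $Q$ with CM cokernels.
\item Up to free summands, every $(c+1)$st syzygy $E$ is the $c$th syzygy of a module $Q$ which is zero or unmixed of codimension $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $Z=\Theta(M)^\vee$. Dualizing the truncation maps gives morphisms $Z\to M$ and $Z\to M'$ with short cones. Thus $M$ and $M'$ map with short cones to the homotopy pushout $Z_1$, which therefore has no negative cohomology. Apply lemma \ref{kill} to get $Z_1\to Q$. The maps $M\to Q$ and $M'\to Q$ have short cones, so they are injective with CM cokernels.

(2) Let $\Theta=(\tau_{>0}\mathbf R\Hom(E,R))[-c]$. Since $\operatorname{codim}H^q(\Theta)>q$, the complex $\Theta^\vee$ has no negative cohomology. Lemma \ref{kill} gives $\Theta^\vee\to Q$ with short cone, whence $\Theta(Q)\cong\Theta$. Conclude by the preceding paragraph and proposition \ref{known}(3).
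\end{proof}

\begin{definition}
Let $\fa$ be a complete intersection ideal of height $c$. An $R/\fa$-module $N$ is \emph{null} if $\chi(N)=0$ for every function $\chi$ from $R/\fa$-modules to an abelian group which is additive on exact sequences, is invariant under twists, and vanishes on complete intersection rings of codimension $c$.
\end{definition}

The next lemma is a graded form of a theorem of Claborn and Fossum \cite{CF}; see also \cite{Sm}.

\begin{lemma}\label{null}
For each module $N$ of codimension $\ge c$ there is an ideal $\fb$ of height $\ge c$ annihilating $N$, such that $N$ is null over $R/\fa$ whenever $\fa\subset\fb$.
\end{lemma}

\begin{proof}
We first show that the cycle of a homogeneous prime $\fp$ of height $j$ is an integral combination of cycles of homogeneous complete intersections of height $j$. Induct on the number of variables, writing $R=R'[X]$ and $\fp'=\fp\cap R'$. If $\fp=\fp'R$ we are done.

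Otherwise $\fp'$ has height $j-1$, and $[R'/\fp']=\sum\pm[R'/\fc_i]$ with $\fc_i$ complete intersections. Choose a form $\varphi\in\fp$ generating the extension of $\fp$ to $\operatorname{Frac}(R'/\fp')[X]$. If the $\fc_i$ have minimal primes other than $\fp'$, replace $\varphi$ by a form $a\varphi+b$, where $a\in R'\setminus\fp'$ lies in all those primes and $b\in\fp'$ lies in none. Now $\varphi$ is regular modulo each $\fc_iR$, so
\[
[R/(\fp',\varphi)]=\sum\pm[R/(\fc_i,\varphi)].
\]
The left side is $[R/\fp]$ plus cycles of primes extended from $R'$, to which the induction applies.

Let $\Gamma$ be the group generated by all modules of codimension $\ge c$, subject to the three kinds of relations in the definition. A complete intersection of height $j>c$ has class zero, being the cokernel of an injection between two twists of one of height $j-1$. Suppose that all modules of codimension $>j$ have class zero. Then the class of a module of codimension $j\ge c$ depends only on its cycle, and so is zero too. By descending induction $\Gamma=0$.

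The equation $[N]=0$ follows from finitely many relations. Take for $\fb$ the common annihilator of $N$ and the modules which occur in them.
\end{proof}

\section{Four Links of Modules}

Modules, unlike ideals, have direct sums, so many links can be performed at once. This is the source of our bound.

Fix a complete intersection $\Rb=R/\fa$ of codimension $c$. Choose forms $l_1,\dots,l_d$ giving a system of parameters of $\Rb$, and let $A=k[l_1,\dots,l_d]\subset R$. A module killed by a power of $\fa$ is CM exactly when it is $A$-free. It is zero or unmixed of codimension $c$ exactly when it is $A$-torsion free. Write $M^*=\Hom_A(M,A)$, which is a twist of $\Ext^c_R(M,R)$. In this section all modules are $\Rb$-modules.

\begin{definition}
A CM module $G$ is \emph{self-dual of weight $w$} if it has a perfect symmetric $A$-bilinear form with values in $A$, such that $\langle ra,b\rangle=\langle a,rb\rangle$ for $r\in R$ and $\deg\langle a,b\rangle=\deg a+\deg b-w$.

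Submodules $L,L'$ of a free $\Rb$-module $\FF$ are \emph{linked with weight $w$} if they are each other's orthogonals for the form pulled back along a surjection from $\FF$ to such a $G$.
\end{definition}

The ring $\Rb$ is self-dual of some weight $\sigma$. If $X$ is CM, the hyperbolic module $X\oplus X^*(-w)$ is self-dual of weight $w$. Twisting by $-1$ raises weights by two. If $K\subset G$ has torsion free quotient, then $K^{\perp\perp}=K$.

\begin{definition}
Write $M\simeq M'$ if $M$ and $M'$ embed in one module with CM cokernels. Pushouts show that this is an equivalence relation.

A \emph{cover} is a surjection $\varphi:E\to M$ with $E$ a CM module, and we put $T(\varphi)=\coker(M^*\to E^*)$. Write $(E,M)\sim(E',M')$ if there are covers $\varphi:E\to M$ and $\varphi':E'\to M'$ with $T(\varphi)\cong T(\varphi')$. This relation respects direct sums.
\end{definition}

If $E$ is self-dual of weight $w$, then $E/(\ker\varphi)^\perp\cong T(\varphi)(-w)$.

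\begin{lemma}\label{covers}
Let $M\simeq M'$. Then $(E,M)\sim(E',M')$ for two covers with the same kernel. Moreover $T(\varphi)\simeq T(\varphi')$ for all covers $\varphi$ of $M$ and $\varphi'$ of $M'$.
\end{lemma}

\begin{proof}
Embed $M,M'$ in $Q$ with CM cokernels, take a cover $\psi$ of $Q$, and let $E,E'$ be the preimages of $M,M'$. They are CM. Since $Q/M$ and $Q/M'$ are $A$-free, the snake lemma identifies $T(\psi)$ with both $T(\psi|_E)$ and $T(\psi|_{E'})$.

It remains to compare two covers of one module. Choose a free module mapping onto their fibre product. This is a third cover, and its module $T$ contains the other two with CM cokernels.
\end{proof}

The cancellation in the next proof is of the kind used in Heller's criterion for equality in a Grothendieck group \cite{He}.

\begin{lemma}\label{cancel}
Let $M\simeq M'$ be null modules and let $w\in\mathbb Z$. Then
\[
(G,M\oplus H)\sim(G',M'\oplus H')
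\]
with $H,H'$ self-dual of weight $w$ and $G,G'$ self-dual of weight $w+1$.
\end{lemma}

\begin{proof}
For CM modules write $X\equiv X'$ if there is a relation $(E,H)\sim(E',H')$ such that $H,H'$ are self-dual of weight $w$, while $X\oplus E$ and $X'\oplus E'$ are self-dual of weight $w+1$. Put $X^+=X^*(-w-1)$.

The relation $\equiv$ is symmetric and respects sums. It is reflexive because $(X^+,0)\sim(X^+,0)$. Adding $(Z,0)\sim(Z,0)$ shows that $X\oplus Z\equiv X'\oplus Z$ implies $X\equiv X'$. Hence it is transitive: from $X\equiv X'\equiv X''$ we get $X\oplus X'\equiv X'\oplus X''$, and we cancel $X'$. Self-dual modules of weight $w+1$ are $\equiv0$, so the classes form a group in which $X^+$ is inverse to $X$.

If $(E,H)\sim(E',H')$ with $H,H'$ self-dual of weight $w$, then $E^+\equiv E'^+$, and so $E\equiv E'$. This has two consequences.

First, $(H,H)\sim(0,0)$ shows that self-dual modules of weight $w$ are also $\equiv0$. Thus $X^*(-w)\equiv X^*(-w-1)$ for every $X$, so classes are invariant under twists. Therefore self-dual modules of all weights are $\equiv0$.

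Second, let $0\to U\to X\to W\to0$ be an exact sequence of CM modules. Then $(X,W)\sim(U\oplus W,W)$. Adding the identity cover of $W^*(-w)$ to both sides, we find that $X\equiv U\oplus W$.

Every module has a finite resolution by CM modules. By the resolution theorem for Grothendieck groups, the class map extends to an additive function $\chi$ on all modules. It is twist invariant and vanishes on complete intersections of codimension $c$, so $\chi(M)=\chi(M')=0$. The covers $(E,M)\sim(E',M')$ of lemma \ref{covers} have the same kernel, and therefore $E\equiv E'$. Add to them a relation which witnesses this.
\end{proof}

\begin{proposition}\label{game}
Let $I,I'$ be nonzero ideals of $\Rb$ such that $\Rb/I\simeq\Rb/I'$, these modules are torsion free, and their duals are null. Let $w\in\mathbb Z$. Then there are a free module $\FF$ with basis $u_0,\dots,u_r$, where $\deg u_0=0$, and submodules $L_2,\dots,L_6$ such that:
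\begin{enumerate}
\item consecutive submodules are linked, with weights $w,\ w+1,\ w+1,\ w$;
\item $L_2$ and $L_6$ consist of the vectors whose $u_0$-coordinate lies in $I$ and in $I'$ respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $j=w-\sigma$, $M=(\Rb/(0:I))(-j)$ and $M'=(\Rb/(0:I'))(-j)$. Up to a common twist these are $T(\Rb\to\Rb/I)$ and $T(\Rb\to\Rb/I')$. They are therefore torsion free and null, and $M\simeq M'$ by lemma \ref{covers}.

Take covers $\varphi:G\to M\oplus H$ and $\varphi':G'\to M'\oplus H'$ from lemma \ref{cancel}, and identify
\[
Y=G/(\ker\varphi)^\perp\cong G'/(\ker\varphi')^\perp.
\]
Let a free module $\FF'$ map onto $G\times_YG'$. The kernels $L_3',L_4',L_5'$ of its maps to $M\oplus H$, $Y$ and $M'\oplus H'$ are consecutively linked with weight $w+1$.

Let $\FF=\Rb u_0\oplus\Rb u_1\oplus\FF'$ with $\deg u_1=j+1$, and put $L_i=\Rb u_1\oplus L_i'$ for $i=3,4,5$. The plane spanned by $u_0,u_1$ is hyperbolic of weight $w+1$, and $\Rb u_1$ is its own orthogonal there. This gives the two middle links.

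Lift $\FF'\to M\oplus H$ to a map $\FF'\to\Rb(-j)\oplus H$. Since $0:I$ is a proper ideal, the lift is onto by Nakayama's lemma. Extend it by $u_0\mapsto(1,0,0)$ and $u_1\mapsto0$ to a surjection from $\FF$ to $\Rb\oplus\Rb(-j)\oplus H$. This module is self-dual of weight $w$, with the hyperbolic form on the first two summands. In it $I\oplus\Rb(-j)\oplus H$ and $0\oplus(0:I)(-j)\oplus0$ are mutual orthogonals, and their preimages are $L_2$ and $L_3$. The same argument links $L_6$ to $L_5$.
\end{proof}

\section{From Modules to Ideals}

We now realize a prescribed free module as a subquotient of $R$, in such a way that every symmetric form on it is induced by multiplication. The construction takes place in three variables, and this is where $c\ge3$ is needed.

Let $P=k[x,y,z]$ have pairwise coprime positive weights $e_1,e_2,e_3$, and let $\fm=(x,y,z)$. Recall that the $\fm$-primary Gorenstein ideals of socle degree $t$ are the annihilators $\{a:F(aP)=0\}$ of nonzero functionals $F:P\to k$ supported in degree $t$.

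\begin{proposition}\label{frame}
Given integers $\delta_0=0,\delta_1,\dots,\delta_r$, there are an integer $\gamma>0$ and $\fm$-primary ideals $\fk,\fk_0,\fn,\fn',\fn'',J,J',J_0$ with the following properties, where $D=e_3\gamma$.
\begin{enumerate}
\item We have $\fm\fk\subset\fk_0\subset\fk$, and $\fk/\fk_0$ has a basis of monomials $v_0,\dots,v_r$ with $\deg v_i=D+\delta_i$. The products $v_iv_j$ $(i\le j)$ form a basis of $\fk^2/\fk\fk_0$. Moreover $v_0=z^\gamma$ and $\fk_0+(v_1,\dots,v_r)\subset(x,y,z^{\gamma+1})$.
\item The ideals $J,J'$ are Gorenstein of socle degrees $2D+2e_1$ and $2D+2e_1+1$, and $J+\fk_0=J'+\fk_0=\fk$. The ideal $J$ links $\fn$ to $\fn'$, and $J'$ links $\fn'$ to $\fn''$. Each of $\fn:\fm$, $\fn':\fm$, $\fn'':\fm$ lies in $\fk$.
\item The ideal $J_0$ is Gorenstein, $J_0:(x,y)=\fn$, and $J_0:z^\gamma=(x,y,z^{\gamma+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
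Put $\varepsilon=e_1e_2$, $\xi=x^{e_2}$, $\eta=y^{e_1}$ and $\Delta=4\max|\delta_i|$. Every integer $\ge\varepsilon$ is the degree of a monomial in $x,y$. Choose integers $b_0=0,b_1,\dots,b_{r+1}$ with $b_i>2b_{i-1}+\Delta$, and with $\varepsilon b_i\equiv\delta_i\pmod{e_3}$ for $i\le r$. For $\gamma\gg0$ set $\gamma_i=\gamma+(\delta_i-\varepsilon b_i)/e_3$ for $i\le r$, and $\gamma_{r+1}=0$. The $\gamma_i$ are strictly decreasing. Define
\[
Y_j=\xi^{b_j-b_{j-1}}+\eta^{b_j-2b_{j-1}}Y_1\cdots Y_{j-1},\qquad
p_i=Y_1\cdots Y_i\,z^{\gamma_i},\qquad v_i=\eta^{b_i}z^{\gamma_i}
\]
for $1\le j\le r+1$ and $0\le i\le r+1$. The $Y_j$ are pairwise coprime and prime to $xy$, and $p_i\equiv v_i\pmod x$.

The ideal $\fs=(p_0,\dots,p_{r+1})$ has height two. It is generated by the maximal minors of a bidiagonal matrix with entries $Y_j$ and $z^{\gamma_{j-1}-\gamma_j}$, so $O=P/\fs$ is Cohen-Macaulay. Its minimal primes are the $(z,Y)$ with $Y$ an irreducible factor of some $Y_j$. In particular $x$ and $y$ are nonzerodivisors on $O$.

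(1) Let $\fk=\fs+(x)=(x,v_0,\dots,v_{r+1})$ and $\fk_0=(x,v_{r+1})+\fm\fk$. Suppose that $v_av_b$ divides $v_iv_j$, where $a\le b\le r+1$ and $i\le j\le r$. The exponents of $y$ show that $b\le r$, and degrees then give
\[
0\le\varepsilon(b_i+b_j-b_a-b_b)\le\delta_i+\delta_j-\delta_a-\delta_b\le\Delta.
\]
By the growth of the $b_i$ this forces $(a,b)=(i,j)$. So the $v_iv_j$ are distinct monomials outside the monomial ideal $\fk\fk_0$. The rest of (1) is clear.

(2) Let $g_1=p_{r+1}$ and $g_2=\sum_{i\le r}m_ip_i$, where $m_i$ is a monomial in $x,y$ of degree $\Delta+\varepsilon-\delta_i$. Modulo $Y_j$ we have
\[
g_2\equiv z^{\gamma_{j-1}}\bigl(m_{j-1}Y_1\cdots Y_{j-1}+\text{a multiple of }z\bigr).
\]
Hence $g_1,g_2$ is a regular sequence. At a prime $(z,Y)$ with $Y\mid Y_j$, both $(g_1,g_2)$ and $\fs$ localize to $(Y_j,z^{\gamma_{j-1}})$.

Put $\fs'=(g_1,g_2):\fs$. It follows that $\fs\cap\fs'=(g_1,g_2)$ and that $\fs'O$ contains a nonzerodivisor. Thus $\fs'O\cong\omega_O(-t)$, where $t=\deg g_1+\deg g_2-e_1-e_2-e_3$. By proposition \ref{known}(4), for each monomial $h\ne1$ in $x,y$ the ideal
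\[
J(h)=\fs+h\fs'
\]
is Gorenstein of socle degree $t+\deg h$.

The number $t-D$ does not depend on $\gamma$. So for $\gamma\gg0$ there are such monomials $h,h'$, divisible by $x^3$, of degrees $2D-t$ and $2D-t+1$. Put
\[
J=J(x^2h),\qquad J'=J(x^2h'),\qquad \fn'=\fs+x^2(x,y),
\]
\[
\fn=J(h):(x,y),\qquad \fn''=J(h'):(x,y).
\]
Both $J$ and $J'$ lie between $\fs$ and $\fn'$. Since $x$ is regular on $O$, we have $J:\fn'=\fn$ and $J':\fn'=\fn''$. All three ideals $\fn,\fn',\fn''$ lie in $\fs+(x^2)$, whose quotient by $x$ is $\fk$. This proves (2).

(3) Let $F$ be a functional with annihilator $J(h)$, so that $F$ is supported in degree $2D$. Let $F'$ extract the coefficient of $z^{2\gamma}$, and let $J_0$ be the annihilator of $F+F'$. As $x$ and $y$ kill $F'$, we have $J_0:(x,y)=J(h):(x,y)$. As $z^\gamma=p_0$ kills $F$, the ideal $J_0:z^\gamma$ is the annihilator of $z^\gamma F'$, which is $(x,y,z^{\gamma+1})$.
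\end{proof}

Now suppose that $\fa$ is generated by a regular sequence $x,y,z,f_4,\dots,f_c$ in $R$, where $x,y,z$ have degrees $e_1,e_2,e_3$. Then $B=R/(f_4,\dots,f_c)$ is finite and free over $A\otimes_kP$. So extension of ideals from $P$ to $B$ commutes with intersections and quotients, and $B/\fb B$ is $A$-free for every $\fm$-primary ideal $\fb$.

Since $B$ is Gorenstein, $\Hom_{A\otimes P}(B,A\otimes P)$ is a free $B$-module on one generator $\operatorname{tr}$, which lowers degrees by $\sigma$. If $F$ is a functional defining a Gorenstein ideal $J\subset P$ of socle degree $t$, then $(1\otimes F)\circ\operatorname{tr}$ makes $B/JB$ self-dual of weight $t+\sigma$. In particular $B/JB$ is Gorenstein.

Let $\FF$ be a free $\Rb$-module with basis $u_i$ of degrees $\delta_i$. Identifying $u_i$ with $v_i$ gives a surjection
\[
\pi:\fk B\longrightarrow\fk B/\fk_0B=\FF(-D).
\]
The next proof adds two functionals, as one does for connected sums of Gorenstein rings \cite{AAM}.

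\begin{proposition}\label{lift}
Let an $\fm$-primary Gorenstein ideal $J\subset P$ of socle degree $t$ link $\fn$ to $\fn'$. Assume that $J+\fk_0=\fk$ and that $\fn:\fm$ and $\fn':\fm$ lie in $\fk$. If $L,L'\subset\FF(-D)$ are linked with weight $t+\sigma$, then
\[
I=\fn B\cap\pi^{-1}(L)\quad\text{and}\quad I'=\fn'B\cap\pi^{-1}(L')
\]
define linked subschemes of $\Pn$.
\end{proposition}

\begin{proof}
Let $q$ be the form which links $L$ to $L'$, pulled back from the self-dual module $G$. The $\Rb$-module $\fk^2B/\fk\fk_0B$ is free on the $v_iv_j$, and $B/\fk^2B$ is $A$-free. So there is a homogeneous $A$-linear map $F_q:B\to A$ with
\[
F_q(ab)=q(\pi a,\pi b)\qquad(a,b\in\fk B).
\]
Let $F_J:B\to A$ be the functional attached above to $J$. It has the same degree as $F_q$. Put $F=F_J+F_q$, and take orthogonals in $B$ with respect to $(a,b)\mapsto F(ab)$. We omit twists. Since $\fn\fn'\subset J$,
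\begin{equation}\label{pair}
F(ab)=q(\pi a,\pi b)\qquad(a\in\fn B,\ b\in\fn'B).
\end{equation}

The map $\pi$ is onto on $\fn B$ and on $\fn'B$. Let $N$ and $N'$ be its kernels there. By \eqref{pair}, $F$ induces a $B$-linear map $N\to(B/\fn'B)^*$, and we claim that it is onto. The map induced by $F_J$ is onto, because $F_J$ identifies $(B/\fn'B)^*$ with $\fn B/JB$ and $\fn B=N+JB$. The map induced by $F_q$ lands in $(B/\fk B)^*$. This submodule lies in $\fm(B/\fn'B)^*$, because
\[
J:\fk\subset J:(\fn':\fm)=J+\fm\fn.
\]
The claim follows from Nakayama's lemma. Likewise $N'\to(B/\fn B)^*$ is onto.

Consequently $N^\perp=\fn'B$ and $N'^\perp=\fn B$. As $N\subset I$ and $N'\subset I'$, equation \eqref{pair} gives $I^\perp=I'$ and $I'^\perp=I$. In terms of the ideal $\widetilde J=B^\perp$, this says that $\widetilde J:I=I'$ and $\widetilde J:I'=I$.

It remains to show that $B/\widetilde J$ is self-dual, and hence Gorenstein of dimension $d$. By \eqref{pair}, $\fr=(\fn B)^\perp$ is the kernel of $\fn'B\to G$. So $B/\fr$ is an extension of $B/\fn'B$ by $G$, and is $A$-free. The map $\fn B\to(B/\fr)^*$ is onto, since $N$ maps onto $(B/\fn'B)^*$ and $\fn B$ maps onto $G^*$. The map $\fr\to(B/\fn B)^*$ is onto since $\fr\supset N'$. Both maps have kernel $\widetilde J$.

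Thus $B/\widetilde J$ is $A$-free. The map $B/\widetilde J\to(B/\widetilde J)^*$ carries $\fn B/\widetilde J$ isomorphically to $(B/\fr)^*$, and induces the isomorphism $B/\fn B\to(\fr/\widetilde J)^*$ on the quotients. It is therefore bijective.
\end{proof}

\section{Rao's Correspondence}

The last two sections provide the four middle links of our chain. Two more links at each end lead to the given subschemes.

\begin{theorem}\label{eight}
Let $V,V'\subset\Pn$ be subschemes of pure codimension $c\ge3$ over any field. If $\E_V$ and $\E_{V'}$ are stably equivalent, then $V$ and $V'$ are joined by eight Gorenstein links.
\end{theorem}

\begin{proof}
By proposition \ref{hull}, $R/I_V$ and some twist $(R/I_{V'})(h)$ embed with CM cokernels in a module $Q$. Let $\fb$ be an ideal of height $c$ which annihilates $Q$ and satisfies lemma \ref{null} for both $\Ext^c(R/I_V,R)$ and $\Ext^c(R/I_{V'},R)$.

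Choose a regular sequence $x,y,f_4,\dots,f_c$ in $\fb$, with $x,y$ of coprime degrees $e_1,e_2$, and let $\fc$ be the ideal it generates. Choose forms $\ell,\ell'$ of positive degree and $z_0\in\fb$, all regular modulo $\fc$, such that $\deg\ell-\deg\ell'=h$ and $z=z_0\ell\ell'$ has degree prime to $e_1e_2$. Put
\[
\fa=\fc+(z),\qquad I=\fc+\ell I_V,\qquad I'=\fc+\ell'I_{V'}.
\]
The ideals $I,I'$ contain $\fa$ strictly. There is an exact sequence
\begin{equation}\label{bdl}
0\to(R/I_V)(-\deg\ell)\to R/I\to R/(\fc,\ell)\to0,
\end{equation}
and a similar one for $I'$. These sequences and their duals show that $I/\fa$ and $I'/\fa$ satisfy the hypotheses of proposition \ref{game}.

Apply that proposition with $w=\sigma+2e_1$, and then apply proposition \ref{frame} with $\delta_i=\deg u_i$. Let $(\fn_2,\dots,\fn_6)=(\fn,\fn',\fn'',\fn',\fn)$, and define $W_i$ by the ideal
\[
I_i=\fn_iB\cap\pi^{-1}(L_i(-D))\subset B\qquad(2\le i\le6).
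\]
Twisting by $-D$ adds $2D$ to the weights. Hence proposition \ref{lift}, used with $J,J',J',J$ in turn, links $W_i$ to $W_{i+1}$ for $2\le i\le5$.

We now join $V$ to $W_2$ by two links, computing in $B$. Since $z_0\ell'\in I_V$ and $\fa:\ell=(x,y,z_0\ell')$, the complete intersection $(x,y,z^\gamma z_0\ell')$ links $V$ to the subscheme $W_1$ with ideal
\[
I_1=(x,y)+z^\gamma\bigl((x,y,z_0\ell'):I_V\bigr)=(x,y)+z^\gamma(\fa:I).
\]
This ideal contains $(x,y,z^{\gamma+1})$, and hence the Gorenstein ideal $J_0B$. By proposition \ref{frame}(3) and the equality $\fa:(\fa:I)=I$,
\[
J_0B:I_1=\fn B\cap\bigl((x,y,z^{\gamma+1}):(\fa:I)\bigr)=\fn B\cap\bigl((x,y)+z^\gamma I\bigr).
\]
By proposition \ref{frame}(1), an element $a\in\fk B$ lies in $(x,y)+z^\gamma I$ exactly when the $u_0$-coordinate of $\pi(a)$ lies in $I/\fa$. Therefore $J_0B:I_1=I_2$. In the same way two links join $V'$ to $W_6$.
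\end{proof}

\begin{theorem}\label{rao}
For $3\le c\le n$, the map $V\mapsto\E_V$ induces a bijection from the even Gorenstein linkage classes of pure codimension $c$ in $\Pn$ to the stable equivalence classes of reflexive sheaves satisfying $(*)$. Any two members of a class are joined by eight links.
\end{theorem}

\begin{proof}
By proposition \ref{known} and theorem \ref{eight}, only surjectivity remains. Given $\E$, take $Q$ from proposition \ref{hull}(2). Choose $\fa\subset\operatorname{Ann}Q$ as in section 3, and a surjection $\FF\to Q$ from a free $\Rb$-module whose first basis element has degree zero. Apply proposition \ref{frame} to $\FF$. The kernel $I$ of $\fk B\to\FF(-D)\to Q(-D)$ gives an exact sequence
\[
0\to Q(-D)\to B/I\to B/\fk B\to0
\]
whose last term is CM. So $B/I$ is unmixed of codimension $c$, and $\Theta(B/I)\cong\Theta(Q)(-D)$. The subscheme it defines has the required stable class.
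\end{proof}

\begin{remark}
For $c=2$ the bijection is \cite[theorem 2.11]{No}, but no class has a bound on the number of links. Indeed, two links give an isomorphism $I/J\cong(I'/J')(h)$ with $J,J'$ generated by two elements, so they change the number of generators by at most two. On the other hand the basic double link $(f)+gI$, with $f\in R_+I$ and $\deg g>0$, has one more generator than $I$.
\end{remark}

\begin{proposition}\label{lower}
Every even linkage class of codimension $c\ge3$ other than the ACM class has two distinct members which are not joined by two links.
\end{proposition}

\begin{proof}
Let $V_0$ be in the class. Choose a regular sequence $g_1,g_2,f_4,\dots,f_c,\ell$, all but the last in $I_{V_0}$, with $\deg g_1=\deg g_2=e$. Define the basic double links
\[
I_V=(g_1,g_2,f_4,\dots,f_c)+\ell I_{V_0},\qquad I_{V'}=(g_1^2,g_2^2,f_4,\dots,f_c)+\ell I_{V_0}.
\]
By sequences like \eqref{bdl}, $\Ext^i(R/I_V,R)\cong\Ext^i(R/I_{V'},R)$ for all $i>c$, and one of these modules is nonzero.

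Suppose that $V,V'$ are linked to one scheme $W$ by ideals $J,J'$ whose quotient rings have $a$-invariants $a,a'$. Then $I_V/J\cong\omega_W(-a)$. So $\Ext^i(R/I_V,R)(-a)$ depends only on $W$ for $i>c$; for $i=c+1$ it is a fixed twist of the cokernel of $R\to\Hom(\omega_W,\omega_W)$. The same holds for $V'$ and $a'$, and therefore $a=a'$.

Write $h_M(t)$ for $(1-t)^d$ times the Hilbert series of $M$. We get
\[
h_{R/I_V}-h_{R/I_{V'}}=h_{R/J}-h_{R/J'},
\]
and the right side is symmetric about $(a+d)/2$. But the left side equals
\[
\frac{-2t^e+3t^{2e}-t^{4e}}{(1-t)^2}\cdot\frac{1-t^{\deg\ell}}{1-t}\cdot\prod_{i=4}^c\frac{1-t^{\deg f_i}}{1-t},
\]
whose lowest and highest coefficients are $-2$ and $-1$. This is a contradiction.
\end{proof}

\section{Links to a Complete Intersection}

For reduced ACM schemes a different construction halves the length of the chain. All its links are by twisted anticanonical divisors, as in \cite{KMMNP}. In this section $k$ is algebraically closed.

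Let $Y$ be generically Gorenstein of pure codimension $c-1$. Write $O_Y=R/I_Y$, and let $Q_Y$ be obtained by inverting the homogeneous nonzerodivisors. A \emph{fractional ideal} is a finitely generated graded submodule of $Q_Y$ containing a nonzerodivisor. It is \emph{canonical} if it is isomorphic to a twist of $\omega_Y$. Quotients of fractional ideals are taken in $Q_Y$. If $\fw$ is canonical, then $\fw:(\fw:\cA)=\cA$ whenever $\cA$ satisfies $S_2$. This applies to Cohen-Macaulay fractional ideals, and to ideals of subschemes of pure codimension $c$ when $Y$ is ACM.

\begin{remark}\label{anti}
Let $Y$ be ACM, and let $\cA,\cB$ be proper ideals of $O_Y$ with $\fw:\cA=\cB$ and $\fw:\cB=\cA$. Then both contain $\fw:O_Y=\fw$, so they define linked subschemes by proposition \ref{known}(4).

In particular, subschemes of pure codimension $c$ with ideals $\cA$ and $u\cA$, where $u$ is a homogeneous unit of $Q_Y$, are joined by two links. One uses $\fw$ and $u\fw$, with $\fw$ so small that $\fw:\cA$ is a proper ideal.
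\end{remark}

\begin{lemma}\label{union}
Let $C,\Lambda$ be generically Gorenstein of pure codimension $c-1$, with no common component. Assume that $C$ is ACM and that $\cK=I_CO_\Lambda$ is a Cohen-Macaulay module. Let $V\subset C$ have pure codimension $c$, and let $f$ be a form, regular on $C$, with $fI_V\subset I_C+I_\Lambda$.

Fix a canonical fractional ideal $\fw\subset Q_\Lambda$. Let $g$ be a form of sufficiently large degree, regular on $\Lambda$, such that $\cB=g\fw:\cK$ lies in $\cK$. Then two links join $V$ to the subscheme with ideal
\[
\{a\in I_C+fI_V:\ a|_\Lambda\in\cB\}.
\]
\end{lemma}

\begin{proof}
The sequence $0\to\cK\to O_Y\to O_C\to0$ shows that $Y=C\cup\Lambda$ is ACM. We have $Q_Y=Q_C\times Q_\Lambda$ and $I_\Lambda O_C\times\cK\subset O_Y$.

A canonical fractional ideal $\fw_Y$ meets the two factors in canonical fractional ideals of $C$ and $\Lambda$. We may rescale it by homogeneous units of $Q_C$ and $Q_\Lambda$ of equal degree. So when $\deg g$ is large we can arrange that $\fw_Y\cap Q_\Lambda=g\fw$, and that $\fw_C=\fw_Y\cap Q_C$ satisfies
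\[
\cA=\fw_C:fI_VO_C\subset I_\Lambda O_C.
\]
By remark \ref{anti} on $C$, the ideal $f^{-1}\fw_C$ links $V$ to the subscheme $W\subset C$ defined by $\cA$. The ideal of $W$ in $O_Y$ is $\cA\times\cK$. This ideal and $fI_VO_C\times\cB$ are dual with respect to $\fw_Y$, and both lie in $I_\Lambda O_C\times\cK$. Remark \ref{anti} on $Y$ gives the second link.
\end{proof}

\begin{lemma}\label{restrict}
Let $Y$ have pure codimension $c-1$, let $\cG\subset Q_Y$ be a fractional ideal, and let $2\le j\le c-1$. Let $\fd$ be $R$, or an ideal of height $>j$ containing a nonzerodivisor on $Y$. Then there is an ACM scheme $\Sigma$ of codimension $j$, generically a complete intersection, with
\[
I_\Sigma\subset\fd\quad\text{and}\quad I_\Sigma O_Y=h\cG.
\]
Here $h\in\fd\,(O_Y:\cG)$ is a homogeneous unit of $Q_Y$, whose degree may be taken arbitrarily large.
\end{lemma}

\begin{proof}
Let $v_0,\dots,v_m$ generate $\cG$, with $m\ge1$, and let $K$ be their module of relations over $R$. Form an $(m+1)\times m$ matrix whose columns are general elements of one large degree, the first in $\fd K$ and the others in $K$.

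At a point outside $Z=Y\cup V(\fd)$ the columns take arbitrary values. By the usual dimension count, the rank drops there in codimension at least two, and drops by two in codimension at least six. At a general point of each component of $Y$ the values of the columns fill a hyperplane, so the rank is $m$. Hence the scheme $\Sigma_0$ defined by the maximal minors meets $Z$ in codimension $>j$. It is therefore ACM of codimension two, and it is a local complete intersection wherever the rank is $m-1$.

On $Y$ the signed maximal minors equal $hv_0,\dots,hv_m$ for a homogeneous unit $h$ of $Q_Y$. This factor is linear in the first column, and lies in $O_Y:\cG$ for every first column in $K$. So $h\in\fd\,(O_Y:\cG)$. Finally, cut $\Sigma_0$ by $j-2$ general forms of large degree in $I_Y\cap\fd$.
\end{proof}

The module $\cM$ below comes from Quillen's proof of the Gersten conjecture \cite[\S7]{Qu}. It replaces the extra variable of \cite{MN2}.

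\begin{theorem}\label{four}
Let $V\subset\Pn$ be a reduced ACM subscheme of codimension $c$. Then $V$ is joined to a complete intersection by four Gorenstein links if $c\ge4$, and by five if $c=3$.
\end{theorem}

\begin{proof}
Choose coordinates so that projection from $(1:0:\dots:0)\notin V$ maps $V$ birationally onto its image. Let $\Lambda$ be the reduced cone over that image, and put $R'=k[X_1,\dots,X_n]$. The ring $\cM=(R/I_V)\otimes_{R'}R$, viewed as an $R$-module through the second factor, is a Cohen-Macaulay fractional ideal with $O_\Lambda\subset\cM\subset Q_\Lambda$. The element $s=1\otimes X_0-X_0\otimes1$ is a nonzerodivisor of degree one, and $\cM/s\cM=R/I_V$. Thus
\begin{equation}\label{cone}
\cM=O_\Lambda+s\cM,\qquad I_V=\{a\in R:\ a|_\Lambda\in s\cM\}.
\end{equation}

\emph{The case $c\ge4$.} Let $L\not\subset\Lambda$ be a linear space of codimension $c-1$. Apply lemma \ref{restrict} with $Y=\Lambda$, $\cG=s\cM$, $j=c-2$ and $\fd=I_VI_L$. We obtain $\Sigma\supset L$ with $I_\Sigma O_\Lambda=hs\cM$. Since $I_VO_\Lambda\subset s\cM$, we have $h\in O_\Lambda$.

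Let $f$ be a general form restricting to $h$ on $\Lambda$, and let $f'$ be a general form of large degree in $I_\Lambda$. As $\deg h$ is large, neither choice is constrained outside $\Lambda$, and $\Sigma\cap\Lambda$ has codimension $\ge c$. So $f,f'$ is a regular sequence on $\Sigma$. Neither form vanishes on $L$, or on a component of codimension $c-1$ of the non-Gorenstein locus of $\Sigma$. Define
\[
I_C=I_\Sigma+f'I_L,\qquad I_{C'}=I_\Sigma+(f),\qquad I_{V'}=I_L+(f).
\]
Then $V'\subset C'$ is a complete intersection of codimension $c$. Both $C$ and $C'$ are ACM and generically Gorenstein; for $C$ use the sequence
\[
0\to O_L(-\deg f')\to O_C\to R/(I_\Sigma,f')\to0.
\]
The form $f$ is regular on $C$, and $f'$ is regular on $C'$.

By \eqref{cone},
\[
I_CO_\Lambda=hs\cM,\qquad I_{C'}O_\Lambda=h\cM.
\]
In particular $V\subset C$ and $fI_V\subset I_C+I_\Lambda$, while $f'I_{V'}\subset I_\Lambda$. Choose a canonical $\fw\subset Q_\Lambda$ and a regular form $g$ of large degree with
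\[
\cB=g\fw:hs\cM=gs^{-1}\fw:h\cM\subset hs\cM.
\]
Apply lemma \ref{union} to $(C,V,f,\fw)$ and to $(C',V',f',s^{-1}\fw)$. Since $I_{C'}+f'I_{V'}=I_C+(f)$, two links join $V$ and $V'$ respectively to the subschemes with ideals
\[
\{a\in I_C+fI_V:\ a|_\Lambda\in\cB\}\quad\text{and}\quad\{a\in I_C+(f):\ a|_\Lambda\in\cB\}.
\]
These ideals are equal. Indeed, let $a=b+rf$ with $b\in I_C$ and $a|_\Lambda\in\cB$. Then $rh\in hs\cM$, so $r\in I_V$ by \eqref{cone}. Hence four links join $V$ to $V'$.

\emph{The case $c=3$.} Let $C\supset V$ be a complete intersection of codimension two with no component in common with $\Lambda$. On $Y=C\cup\Lambda$ let $\cG\subset O_C\times\cM$ consist of the pairs with equal images in $R/I_V$. Lemma \ref{restrict}, with $j=2$ and $\fd=R$, gives $\Sigma$ with $I_\Sigma O_Y=h\cG$.

Then $I_\Sigma O_\Lambda=h\cM$, and $I_\Sigma O_C$ is generated by a form $f$ restricting to $h$ on $C$. So $V'=\Sigma\cap C$ is a complete intersection, and $\cK=I_CO_\Sigma=I_{V'}O_\Sigma$ is Cohen-Macaulay. By the choice of $\cG$,
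\begin{equation}\label{match}
a\in I_C+fI_V\iff a|_\Lambda\in hs\cM\qquad(a\in I_\Sigma+I_Y).
\end{equation}

Choose a canonical $\fw\subset Q_\Sigma$, a linear form $\ell$ regular on $\Sigma$, and a regular form $g$ of large degree with $\cB=g\fw:\cK\subset I_YO_\Sigma$. Apply lemma \ref{union} with $\Sigma$ in place of $\Lambda$ and $\ell g$ in place of $g$. By \eqref{match}, it joins $V$ by two links to the subscheme of $\Sigma\cup\Lambda$ with ideal
\[
\ell\cB\times hs\cM=(\ell,s)\cdot(\cB\times h\cM).
\]
The scheme $\Sigma\cup\Lambda$ is ACM because $h\cM$ is Cohen-Macaulay. By remark \ref{anti}, two further links lead to the ideal $\cB\times h\cM$, that is, to the subscheme of $\Sigma$ defined by $\cB$. Finally $g\fw$ links this subscheme to $V'$.
\end{proof}

\begin{proposition}
For all $3\le c\le n$ there is a reduced ACM subscheme of codimension $c$ in $\Pn$ which is not joined to a complete intersection by fewer than three links. Thus for $c\ge4$, four is the least even number for which theorem \ref{four} holds.
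\end{proposition}

\begin{proof}
Fix $m\ge\max(c,4)$, and let $V$ be the cone over $\binom{m+c-1}{c}$ general points of $\mathbb P^c$. Its $h$-vector is $\binom{i+c-1}{c-1}$ for $i<m$ and zero afterwards. The ideal $I_V$ begins in degree $m$ and is not a complete intersection.

Suppose that one or two links join $V$ to a complete intersection, the first being by $J$. Then $I_V/J$ is a twist of the canonical module of the linked scheme, so it has at most $c$ generators. The $h$-vector of $R/J$ therefore agrees with that of $V$ in degrees $<m$ and is at most $c$ in degree $m$. By Macaulay's theorem \cite[4.2.10]{BH} it is at most $c$ in all later degrees. So its values in degrees two and three each occur only once, which is impossible for a symmetric vector.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAM} H. Ananthnarayan, L. Avramov and W. F. Moore, \emph{Connected sums of Gorenstein local rings}, J. Reine Angew. Math. \textbf{667} (2012), 149--176.
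\bibitem{AB} M. Auslander and R.-O. Buchweitz, \emph{The homological theory of maximal Cohen-Macaulay approximations}, M\'em. Soc. Math. France \textbf{38} (1989), 5--37.
\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen-Macaulay Rings}, revised edition, Cambridge University Press, 1998.
\bibitem{CDH} M. Casanellas, E. Drozd and R. Hartshorne, \emph{Gorenstein liaison and ACM sheaves}, J. Reine Angew. Math. \textbf{584} (2005), 149--171.
\bibitem{CF} L. Claborn and R. Fossum, \emph{Generalizations of the notion of class group}, Illinois J. Math. \textbf{12} (1968), 228--253.
\bibitem{EHS} D. Eisenbud, R. Hartshorne and F.-O. Schreyer, \emph{Twenty points in $\mathbb P^3$}, arXiv:1212.1841.
\bibitem{EG} E. G. Evans and P. Griffith, \emph{Syzygies}, London Math. Soc. Lecture Note Ser. \textbf{106}, 1985.
\bibitem{He} A. Heller, \emph{Some exact sequences in algebraic $K$-theory}, Topology \textbf{3} (1965), 389--408.
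\bibitem{KMMNP} J. Kleppe, J. Migliore, R. Mir\'o-Roig, U. Nagel and C. Peterson, \emph{Gorenstein liaison, complete intersection liaison invariants and unobstructedness}, Mem. Amer. Math. Soc. \textbf{154} (2001), no. 732.
\bibitem{MN1} J. Migliore and U. Nagel, \emph{Liaison and related topics: notes from the Torino workshop/school}, arXiv:math/0205161.
\bibitem{MN2} J. Migliore and U. Nagel, \emph{Glicci ideals}, arXiv:1208.6517.
\bibitem{Na1} U. Nagel, \emph{Even liaison classes generated by Gorenstein linkage}, J. Algebra \textbf{209} (1998), 543--584.
\bibitem{Na2} U. Nagel, \emph{Liaison classes of modules}, arXiv:math/0409496.
\bibitem{No} S. Nollet, \emph{Even linkage classes}, arXiv:alg-geom/9412013.
\bibitem{Qu} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341} (1973), 85--147.
\bibitem{Rao} A. P. Rao, \emph{Liaison equivalence classes}, Math. Ann. \textbf{258} (1981), 169--173.
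\bibitem{Sm} W. Smoke, \emph{Perfect modules over Cohen-Macaulay local rings}, J. Algebra \textbf{106} (1987), 367--375.
\bibitem{So} S. Somasundaram, \emph{Gorenstein linkage of ideals and doubly layered filtrations of MCM modules}, arXiv:2611.21901.
\end{thebibliography}

\end{document}
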